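\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{Def}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\La}{\Lambda}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{Meromorphic Functions and a Conjecture of Kodaira}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Kodaira's conjecture and the algebraic dimension}

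\noindent
Can a compact K\"ahler manifold be made projective by an arbitrarily small change of its complex structure? We use the following form of this question.

\begin{Def}
A compact K\"ahler manifold $X$ approaches a class of manifolds if there are a deformation $\mathcal X\to(S,0)$ of $X$ over a complex space and points $t_k\to0$ such that all $X_{t_k}$ belong to that class. It is almost algebraic if it approaches the projective manifolds.
\end{Def}

\noindent
Kodaira \cite{Ko} showed that surfaces are almost algebraic. Demailly, Eckl and Peternell \cite{DEP} tested the general conjecture on blown-up bundles over three-dimensional tori and found no counter-example there. Voisin \cite{Vo} then found counter-examples in every dimension $\ge4$.

On the positive side, after work of Schrack \cite{Sch}, Graf \cite{Gr} and Claudon--H\"oring--Lin \cite{CHL}, Lin settled three cases: threefolds \cite{Li1}, manifolds of algebraic dimension $a(X)=\dim X-1$ \cite{Li2}, and fibrations in abelian varieties over a curve \cite{Li3}. Recently Hacon and Wang \cite{HW} proved the conjecture for minimal models, extending \cite{BGL}. Their result does not pass to other bimeromorphic models: Voisin's fourfold is a blow-up of a torus.

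We determine how many meromorphic functions are needed for the conjecture to hold.

\begin{thm}\label{main}
Every compact K\"ahler manifold $X$ with $a(X)\ge\dim X-3$ is almost algebraic.
\end{thm}

\noindent
The bound is optimal in every dimension $n\ge4$. Indeed, if $M$ is Voisin's fourfold, then $M\times\PP^{n-4}$ has algebraic dimension $n-4$, and its small deformations are projective bundles over deformations of $M$ \cite[\S4]{DEP}.

In particular, a K\"ahler fourfold is almost algebraic as soon as it has one non-constant meromorphic function, and so is every K\"ahler manifold with $\kappa(X)\ge\dim X-3$. The theorems of \cite{Li1,Li2} are special cases and are not used in the proof.

\medskip\noindent
Let $\cM$ be the class of compact K\"ahler manifolds having a dominant meromorphic map to a projective variety with Moishezon general fibre. Equivalently, the general fibre of the algebraic reduction is Moishezon. The Kuranishi family is complete at all points near the origin, so approaching is transitive. Theorem \ref{main} therefore follows from two statements.

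\begin{prop}\label{A}
If $a(X)\ge\dim X-3$, then $X$ approaches $\cM$.
\end{prop}

\begin{prop}\label{B}
Every manifold in $\cM$ is almost algebraic.
\end{prop}

\noindent
Except in Section 3, we deform by regluing along vertical vector fields, as in \cite{Ko,CHL,Li2,HW}. On an arbitrary model these fields have poles. We choose the regluing by means of the Mumford--Tate group, and show that this choice avoids all the poles at once. The argument adapts Dumitrescu's theorem on meromorphic geometric structures \cite{Du} to the polar divisors. The idea of using weights to control special subvarieties is in \cite{Li2}.

\medskip\noindent
We use freely the following facts.
\begin{itemize}
\item Relative cycle and Douady spaces of compact K\"ahler spaces have countably many components, all compact. Relative Albanese maps, rational quotients, automorphism groups and quotients by these groups exist \cite{Fu,Ca81,Ca85}. Call a set \emph{large} if it is not contained in countably many proper analytic subsets. Subvarieties given in a large set of fibres then belong, for a large set, to one compact family.
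\item Campana's criterion \cite{Ca81}: a variety bimeromorphic to a compact K\"ahler manifold is Moishezon if two general points lie on a connected curve. So a fibration over a Moishezon base has Moishezon total space if its general fibre is unirational, or if its general fibre is Moishezon and there is a multisection. Moishezon K\"ahler manifolds are projective.
\item Rosenlicht's theorem \cite{Ro}: the general orbits of an algebraic group on an irreducible variety are separated by invariant rational functions.
\end{itemize}
A \emph{Galois cover} of $X$ will mean a compact K\"ahler manifold $\tilde X$ with an action of a finite group $\Gamma$ and a bimeromorphic morphism $\tilde X/\Gamma\to X$. This includes modifications.

\begin{lem}\label{desc}
If a Galois cover approaches $\cM$, or the projective manifolds, through $\Gamma$-equivariant deformations, then so does $X$.
\end{lem}

\begin{proof}
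Taking quotients gives a deformation of $\tilde X/\Gamma$. This space has rational singularities, so the contraction to $X$ deforms along with it \cite[11.4]{KM}. Both classes are stable under generically finite maps of K\"ahler manifolds.
\end{proof}

\section{The fibres of the algebraic reduction}

\noindent
Let $f:X\to B$ be a holomorphic model of the algebraic reduction, with $B$ a projective manifold and general fibre $F$. On a Galois cover we replace $f$ by its Stein factorisation, which is again the algebraic reduction, and keep the notation. All base changes are taken Galois. Let $B^0\subset B$ be a small enough Zariski open set, $T=\Alb(F)$, and $\La_T$ the local system on $B^0$ with fibre $H_1(T,\Q)$.

\begin{prop}\label{list}
If $X\in\cM$, then a Galois cover is of the following type.
\begin{itemize}
\item[(P)] $F$ is projective, and $G=\Aut^0(F)$ is commutative with an open orbit.
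\end{itemize}
If $X\notin\cM$ and $\dim F\le3$, then a Galois cover is of one of the following types.
\begin{itemize}
\item[(S)] There is a dominant $\Gamma$-equivariant map $\pi:X\dto S$ to a surface with $a(S)=0$. Either the general fibre of $(\pi,f)$ is finite or a union of rational curves, or $X$ is bimeromorphic to $S\times Y'$ for an elliptic fibration $Y'\to B$.
\item[(T)] $F$ is bimeromorphic to $T$, and $\La_T=\La_c\oplus\La_v$. Here $\La_c$ is a constant variation of Hodge structure, and $\La_v$ is zero or has rank two and infinite monodromy.
\item[(R)] $T$ is a fixed non-projective $2$-torus, and over $B^0$ the manifold $X$ is a $\PP^1$-bundle over a principal $T$-bundle $Y\to B$. The group $G=\Aut^0(F)$ is a commutative extension of $T$ by $\G_a$ or $\G_m$ with an open orbit. In the second case the bundle is $\PP(\cO\oplus L)$, for a line bundle $L$ on $Y$ whose restrictions $L_b$ lie in $\Pic^0(T)$.
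\item[(R$'$)] $T$ and $Y$ are as in {\rm(R)}, and $X=\PP(\cO\oplus L)$ over $B^0$, where $c_1(L_b)\ne0$ and $c_1(L_b)^2=0$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Projective fibres.} That $\Aut^0(F)$ has an open orbit is Campana's theorem \cite{Ca85}. We recall the reason. Let $P\to B$ be a component of the relative Douady space parametrising very ample divisors $H\subset F$. By Rosenlicht's theorem on the Hilbert scheme, meromorphic functions on $P\times_BX$ separate the general isomorphism classes of triples $(F,H,x)$. So the quotient of $P\times_BX$ by $\Aut^0(F)$ is Moishezon. The quotient of $X$ is then Moishezon too, hence equal to $B$.

Let $G$ be the connected centre of $\Aut^0(F)$. The group $\Aut^0(F)/G$ is affine \cite{Ro}, so $F/G$ is unirational. Thus $X/G$ is Moishezon and equals $B$. So $G$ has an open orbit, and $\Aut^0(F)=G$.

\smallskip\noindent
\emph{A first cover.} Now let the very general $F$ be non-projective, of dimension $\le3$. If $F$ is uniruled, let $X\dto Y$ be the relative rational quotient. Its general fibre is $\PP^1$, and the fibres $F'$ of $Y\to B$ are surfaces. Otherwise put $Y=X$ and $F'=F$. In both cases $F'$ is neither uniruled nor projective, so it has a good minimal model \cite{HP,CHP}. We have $\kappa(F')=0$, since otherwise a direct image of a pluricanonical bundle would give meromorphic functions that are not constant on $F'$.

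By \cite{BGL} the minimal model has a cover $F''$, \'etale in codimension one, which is a torus, a K3 surface, or the product of a K3 surface and an elliptic curve. Here we use that Calabi--Yau threefolds are projective and that terminal threefold singularities are isolated. The minimal model program only alters the support of the pluricanonical divisor. So $F''$ is \'etale over the complement $F^*\subset F'$ of this support, and the preimage of $F^*$ has the same fundamental group as $F''$.

The $F^*$ form a topological fibre bundle $Y^*\to B^0$. Take for $B^0$ an Artin neighbourhood, which is aspherical with good fundamental group \cite[I.2.6]{Se}. Then every subgroup of finite index in $\pi_1(F^*)$ contains the trace of a normal subgroup of finite index in $\pi_1(Y^*)$. Only countably many subgroups occur. Hence, on a Galois cover, $F'$ is itself bimeromorphic to one of the three kinds of manifolds for a large set of $b$. In the torus case this holds for all $b\in B^0$, being a topological condition.

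\smallskip\noindent
\emph{K3 factors.} As $F'$ is not projective, some holomorphic $2$-form on $Y$ is non-zero on $F'$. Its class is flat, and a rational linear map sends this class to the period of the K3 factor. By the Torelli theorem only countably many K3 surfaces occur, so one surface $S$ occurs for a large set of $b$.

A dominant map $F'\dto S$ with connected fibres is unique up to the discrete group $\Aut(S)$, because its fibres are the leaves of the kernel of the $2$-form. So the graphs of these maps form a family which is generically finite over $B$. After base change we get $\pi:Y\dto S$, and by uniqueness $\Gamma$ acts on $S$. Since $f$ is the algebraic reduction, $a(S)=0$. If $F'$ has an elliptic factor, let $Y'$ be the relative Albanese variety. We are in case (S).

\smallskip\noindent
\emph{Monodromy of tori.} A K\"ahler class polarizes $\La_T\otimes\mathbb R$, so $\La_T$ is semisimple. Write $\La_T=\La_c\oplus\La_v$, where $\La_c$ is the largest subsystem with finite monodromy. After base change $\La_c$ is a constant variation, by the theorem of the fixed part.

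We claim that $\La_v$ is polarizable. This is clear if all flat alternating forms on it have type $(1,1)$. Otherwise there is a non-zero flat form of type $(2,0)$. It has rank two because $\dim T\le3$. Its image $U\subset H^{1,0}$ is flat and unitary, and $U\simeq U^\vee\simeq\bar U\subset H^{0,1}$. If $U$ is irreducible, it occurs twice, and so do its Galois conjugates. As the total rank is at most $6$, these are all isomorphic to $U$. If $U$ is reducible, the conjugates of its summands are rank one summands of a polarized variation, and are unitary \cite{De87}. In both cases an integral subsystem of $\La_v$ is unitary, so has finite monodromy. This is a contradiction.

Since $T$ is not projective, $\La_c$ has rank $\ge4$. If $F$ is not uniruled we are in case (T).

\smallskip\noindent
\emph{Ruled fibres.} Here $\dim T=2$ and $\La_v=0$. Over $B^0$ the relative Albanese variety of $Y$ is an \'etale cover of $\Alb(Y)\times_{\Alb(B)}B$. By Abhyankar's lemma, after base change the cover is \'etale over all of $B$. So we may take $Y$ to be a principal $T$-bundle, and $g:X\to Y$ to be holomorphic.

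Suppose $Y\to B$ has a multisection $W$. Then $y\mapsto\sum_{w\in W_b}(y-w)$ is a map $Y\dto T$ which is an isogeny on the fibres, so $a(T)=0$. The quotient of $\Alb(Y)$ by its largest abelian subvariety puts us in case (S).

Suppose there is no multisection. Then no proper subvariety of $Y$ dominates $B$. Indeed, all curves in $T$ are translates of one elliptic curve $E$, so a horizontal divisor would give a multisection of $Y/E\to B$, and $Y/E$ would be Moishezon. In particular $F\to T$ is a smooth $\PP^1$-bundle. Let $\ad F$ be its adjoint bundle. The Hodge class $\xi=g_*(K_{X/Y}^3)$ restricts to $2c_2(\ad F)$ on $T$. If this were non-zero, $\varphi\mapsto f_*(\xi\cup\varphi)$ would split the Hodge structure $H^1(Y)$ over $H^1(B)$, and there would be a multisection. So $c_2(\ad F)=0$.

If $\ad F$ is semistable for very general $b$, then $F\to T$ is flat \cite[\S3]{Si}. Its commutative monodromy group is finite or lies in $\G_m$ or $\G_a$. If $F$ could be defined by finite monodromy for a large set of $b$, then $\kappa(-K_F)=1$ would give new meromorphic functions on $X$. So $F$ comes from a non-split extension of $\cO$ by $\cO$, or from $\cO\oplus L_b$ with $L_b\in\Pic^0(T)$ not torsion. After a double cover of $B$ we are in case (R).

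Otherwise, for a large set of $b$, the fibre $F$ comes from an extension of an ideal of finite colength $l$ by a line bundle $L_b$ of positive degree. We have $0=c_2(\ad F)=4l-L_b^2$, and $L_b^2\le0$ since $T$ is not projective. So $l=L_b^2=0$. The destabilising sections are unique, so they sweep out a divisor, and the $L_b$ come from a line bundle $L$ on $Y$. Let $E\subset T$ be the connected kernel of $c_1(L_b)$, an elliptic curve. Pulling back $L$ to $T$ along the orbit of $y$ defines
\begin{equation}\label{Psi}
\Psi:Y/E\to\Pic(T),\qquad\text{lying over}\qquad \psi:B\to\Pic^0(E),\quad b\mapsto L_b|_E .
\end{equation}
The fibres of $Y/E\to B$ map onto translates of $\Pic^0(T/E)$. So $\psi$ is not constant, as otherwise $Y/E$ would be Moishezon. Hence $H^0(T,L_b)=H^1(T,L_b)=0$ for general $b$, and the extension splits uniquely. This is case (R$'$).
\end{proof}

\section{Fibre bundles over surfaces without meromorphic functions}

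\begin{prop}\label{surf}
If $X$ has a Galois cover of type {\rm(S)}, then $X$ approaches $\cM$.
\end{prop}

\begin{proof}
Write $\tilde X$, $\tilde B$, $\tilde S$ for the data on the cover. The minimal model $S$ of $\tilde S/\Gamma$ is a K3 surface or a torus, with negative definite N\'eron--Severi group. Contracting all its curves gives a surface $S_0$ with rational double points, in which every proper analytic subset is finite.

\smallskip\noindent
\emph{Step 1.} We show that, after modifying $X$, the map $X\to S_0$ is a bundle $\cP\times^HZ$ over the complement $S^0$ of a finite set $\Sigma\supset\operatorname{Sing}S_0$. Here $H$ is a linear algebraic group acting on $Z$ over $B$. The principal bundle $\cP$ is meromorphic, in the sense that its associated vector bundles extend coherently to $S_0$.

In the first alternative of (S), $-K_X$ is big over $S_0\times B$, so we may assume that $X\to S_0$ is projective. Off a finite set, $X$ embeds in $\PP(\mathcal E)\times B$ for a coherent sheaf $\mathcal E$ on $S_0$. The frame bundle of $\mathcal E$ maps equivariantly to a Hilbert scheme of $\PP^N\times B$. By Rosenlicht's theorem and $a(S_0)=0$, it maps to a single orbit off a finite set. Take for $H$ the stabiliser.

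In the second alternative choose $Y'\to\tilde B$ flat and equivariant. Then $\tilde X$ is dominated by the blow-up of a $\Gamma$-invariant ideal $I$ on $\tilde S\times Y'$. We claim that the ideal $I_s\subset\cO_{Y'}$ is independent of the general $s\in\tilde S$. The images in $\tilde B$ of its associated subvarieties do not depend on $s$, because $a(\tilde S)=0$. Choose a point $b_j$ in each image. The thickened fibres of $Y'$ over $b_j$ are projective schemes, so the restriction of $I_s$ to each of them is independent of the very general $s$. Thus two very general ideals $I_s$, $I_{s'}$ agree at a point of each of their associated subvarieties, and are equal. Flatness gives the claim. Functorial resolution of the blow-up, and then of its quotient by $\Gamma$, gives a bundle with finite $H$.

Choose $H$ minimal among the meromorphic reductions of $\cP$, with Lie algebra $\mathfrak h$. A section of $(\ad\cP)^\vee$ over $S^0$ is meromorphic, by Hartogs' theorem. By Rosenlicht's theorem it takes its general values in one orbit of $\mathfrak h^\vee$, and so reduces $\cP$ to a stabiliser. Minimality gives
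\begin{equation}\label{inv}
H^0(S^0,(\ad\cP)^\vee)=(\mathfrak h^\vee)^H .
\end{equation}

\smallskip\noindent
\emph{Step 2.} Let $\Omega$ be the holomorphic $2$-form of $S$. Let $(\Xi,0)$ be the smooth germ of deformations of $S$ in which $NS(S)$ stays of type $(1,1)$. All curves persist, so we get a locally trivial family $S_{0,t}$.

Choose a rational class $\alpha\perp NS(S)$ close to a real $(1,1)$-class of positive square orthogonal to $NS(S)$. The orthogonal complement of $\alpha$ in $\langle\operatorname{Re}\Omega,\operatorname{Im}\Omega,\alpha\rangle$ is the period of a nearby member, on which $\alpha$ is a Hodge class of positive square. So projective members accumulate at $0$. By the equivariant Darboux theorem, we can trivialise the family near $\Sigma$ so that the forms $\Omega_t$ are constant there.

\smallskip\noindent
\emph{Step 3.} We deform $\cP$ formally over $\Xi$, keeping it constant near $\Sigma$. Over an Artinian quotient $A$ of $\cO_{\Xi,0}$, the deformation of $S^0$ is given by a closed form $\Omega_A$. The difference $\Omega_A-\Omega$ has compact support in $S^0$, and its class is orthogonal to $NS(S)$.

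Fix a connection $\nabla$ on $\cP$ compatible with the holomorphic structure, and write $R$ for curvature. We need a compactly supported $1$-form $a$, with values in $\ad\cP$ and coefficients in the maximal ideal of $A$, such that
\[ R(\nabla+a)\wedge\Omega_A=0 . \]
Suppose this is solved modulo an ideal of length one, and lift $a$ arbitrarily. The obstruction lies in $H^2_c(S^0,\ad\cP)$. This group is $H^2$ of a coherent extension to $S_0$, hence finite-dimensional, and by Serre duality it is dual to (\ref{inv}). For $\chi\in(\mathfrak h^\vee)^H$, Stokes' theorem gives
\[ \int\chi(R(\nabla+a))\wedge\Omega_A=\int\chi(R(\nabla))\wedge(\Omega_A-\Omega). \]
The class of $\chi(R(\nabla))$ comes from $H^2(BH,\C)$, which is spanned by characters. So it is a combination of Chern classes of line bundles that extend to $S$. The integral vanishes, and there is no obstruction.

\smallskip\noindent
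\emph{Step 4.} Glue the deformed bundle with fibre $Z$ to the trivial deformation of $X$ near $\Sigma$. This gives a formal deformation of $X$ over $\Xi$ with a map to $S_{0,t}\times B$. Deformations of $X$ with such a map are parametrised by a relative Douady space over the product of $\Xi$ with the Kuranishi space. We have found a formal section of its projection to $\Xi$, so there is an analytic one \cite{Ar}. The maps $X_t\to S_{0,t}\times B$ are surjective, with general fibres of dimension $\le1$. Hence $X_t\in\cM$ whenever $S_t$ is projective.
\end{proof}

\section{Periodic vector fields}

\noindent
In this section and the next, $X$ is of type (P), (T) or (R). In case (T) put $G=T$. In case (P) put $\La_c=0$ and $\La_v=\La_T$. In case (R) put $\La_c=\La_T$ and $\La_v=0$. Thus $\La_v$ is always polarizable.

Let $\La$ be the local system with fibre $H_1(G,\Q)$. It is a variation of mixed Hodge structure of weights $-1$ and $-2$, with Hodge filtration $\cF$. In case (P) the family $G$ is algebraic, having projective compactified fibres and a section, so $\La$ is admissible. In case (R) the variation extends over $B$.

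Let $X^0=f^{-1}(B^0)$, except that in case (T) we remove the exceptional locus of $F\to T$. After base change and equivariant modifications we may assume:
\begin{itemize}
\item $f$ is smooth over $B^0$, and $B\setminus B^0$ and $\Delta=X\setminus X^0$ are simple normal crossing divisors;
\item the local monodromies of $\La$ are unipotent, and $\ker(\La\to\La_T)=\Q(1)^k$.
\end{itemize}
We regard $\La$ as a local system on $X^0$, and write $\La^{\rm can}$ for Deligne's canonical extension. The map $\cF^0\La^{\rm can}\to\cF^0\La_T^{\rm can}$ is an isomorphism.

Since $H_1(G,\mathbb Z)$ is the kernel of the exponential map, each local flat section $\lambda$ of $\La_\C$ defines a holomorphic vertical vector field $v_\lambda$ on $X^0$. These fields commute.

Let $D$ be a component of $\Delta$, with monodromy logarithm $N$, and put $\La_D=\ker N$. The limit mixed Hodge structure on $\La_D$ has weights $-1$ and $-2$. Put
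\[ A_D=\operatorname{Gr}^W_{-1}\La_D=\La_c\oplus A_{D,v}. \]
Let $\cL_D\subset\La_D\otimes\mathbb R$ consist of the $\lambda$ for which $v_\lambda$ is holomorphic along $D$. This is a local subsystem, because Laurent coefficients along $D$ obey the identity theorem.

If $\theta\in H^0(X,\Omega_X^1\otimes\La^{\rm can})$ satisfies $\nabla\theta=0$, then $\theta|_D$ takes values in $\La_D\otimes\cO$. We call such a $\theta$ \emph{adapted} if it is $\Gamma$-invariant and $\theta|_D$ takes values in $\cL_D\otimes\cO$ for every $D$.

\begin{prop}\label{glue}
Let $\Theta$ be a finite-dimensional space of adapted forms. There is an equivariant deformation $X_\theta\to B$, parametrised by the small $\bar\theta\in\bar\Theta$, which is obtained by regluing $X$ along the flows of a cocycle of fields $v_\lambda$. On $X^0$ the class of this cocycle is $\overline{[\theta]}\in H^1(X^0,\La_\C)$.
\end{prop}

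\begin{proof}
Take a coordinate polydisc $U_x$ centred at $x\in X$, in which $\Delta$ is a union of coordinate hyperplanes. In a suitable frame $\nabla=d+\sum N_j\,dz_j/z_j$, with commuting nilpotent matrices $N_j$. Let $\varepsilon=\sum z_j\partial_j$ be the Euler field. The operator $\mathrm{Lie}_\varepsilon+\sum N_j$ commutes with $\nabla$. It is invertible on holomorphic $1$-forms, and on sections vanishing at $x$. By Cartan's formula,
\[ s_x=\Big(\mathrm{Lie}_\varepsilon+\sum N_j\Big)^{-1}\iota_\varepsilon\theta \]
satisfies $\nabla s_x=\theta$ and $s_x(x)=0$. These two conditions determine it.

Let $D$ pass through $x$. Since $\nabla s_x$ has no residue, $s_x|_D$ is killed by $N$. Modulo $\cL_D$ it is a flat section of a canonical extension, and it vanishes at $x$, so it is zero. Therefore the flat sections $s_x-s_y$ lie in $\cL_D\otimes\C$ along every $D$. So do their conjugates $c_{xy}$.

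The fields $v_{c_{xy}}$ are thus holomorphic on $U_x\cap U_y$. They commute and form an additive cocycle, so their time one flows satisfy the cocycle condition. Reglue a finite $\Gamma$-invariant cover, slightly shrunk, by these flows.
\end{proof}

\noindent
To check that $\theta$ is adapted, we may treat each $D$ separately and put it in good position. If $f(D)$ has codimension $\ge2$, blowing it up lowers the order of vanishing along $D$ of the top forms pulled back from $B$. So after finitely many blow-ups $f(D)$ is a divisor. After a ramified cover of $B$, the map $f$ is a submersion at the general point of a divisor $D'$ over $D$. A vertical field which is holomorphic along $D'$ is holomorphic along $D$.

\emph{Hence we assume that either $D$ dominates $B$, or $f(D)$ is a divisor and $f$ is generically a submersion along $D$.} The first case occurs only in type (T).

Let $p:D^0\to R$ represent the algebraic reduction of $D$, where $D^0\subset D$ is a small Zariski open set, $R$ is quasi-projective, and $p$ is a topological fibre bundle. Its fibres $\Phi$ lie in fibres of $f$. Pushing a loop of $\Phi$ into the open orbit of a nearby fibre defines a map $H_1(\Phi,\Q)\to\La_D$. Let $\mathcal K_D$ be the image, a local system pulled back from $R$.

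\begin{lem}\label{loc}
$\mathcal K_D$ is contained in $\cL_D$. At a very general point it is a mixed Hodge substructure of $\La_D$.
\end{lem}

\begin{proof}
Choose meromorphic vector fields $v_1,\dots,v_r$ on $X$ which give a basis of $\operatorname{Lie}G$ on the general fibre. They come from $f_*T_{X/B}$, or in case (T) from the dual of $f_*\Omega^1_{X/B}$. Let $x\in D$ be very general and $b=f(x)$. Choose rational functions $f_j$ which are local coordinates on $B$ at $b$. Let $t$ be a local equation of $f(D)$, or $t=1$ if $D$ dominates $B$.

Let $\fg$ be the module of fields $\sum a_iv_i$, with $a_i\in\cO_{B,b}[1/t]$, which are holomorphic at $x$. It does not depend on $x\in\Phi$. The $a_i$ have bounded poles and are subject to $\cO_{B,b}$-linear equations. So the formal solutions form the completion $\hat\fg$, and a convergent element of $\hat\fg$ lies in $\fg$.

\smallskip\noindent
\emph{Step 1: $T_x\Phi$ is contained in the span of $\fg$ at $x$.} We follow the method of \cite{Du}. Let $\sigma$ be a local equation of the polar divisor of the $v_i$. The $m$-jet of $(\sigma,\sigma v_i,f_j)$ at a point of $D$ is well defined up to the algebraic group of jets of coordinate changes and of units. The rational invariants of this action give meromorphic functions on $D$, which are constant on $\Phi$. By Rosenlicht's theorem, the jets at the points of $\Phi$ near $x$ lie in one orbit.

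Differentiate in a direction $\tau\in T_x\Phi$. We get a jet of a vector field $w$ with $w(x)=\tau$ which preserves these data to order $m-1$. Such jets form an inverse system of non-empty finite-dimensional affine spaces. Hence there is a formal field $w$ with $w(x)=\tau$, $w(f_j)=0$ and $[w,v_i]=0$. Writing $w=\sum a_iv_i$, the $a_i$ are constant along the fibres of $f$. So $w\in\hat\fg$, which proves the claim.

By continuity, the inclusion holds on the open part of $\Phi$ where $\fg$ has maximal rank. Every loop can be moved into this part.

\smallskip\noindent
\emph{Step 2: periods.} Let $u=(u_1,\dots,u_r)$ be fibrewise primitives near $x$ of the relative forms dual to the $v_i$. Then $t^mu$ is holomorphic for some $m$. Let $\gamma$ be a loop at $x$ in $\Phi$, with class $\lambda\in\mathcal K_D$. We write vertical invariant fields in the frame $v_i$. Continuation along $\gamma$ then turns $u$ into $u+v_\lambda$.

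By Step 1, $\gamma$ is a trajectory of a time-dependent field $w_s$ in a finite-dimensional subspace of $\fg$. Its flow gives an automorphism $g$ of the germ $(X,x)$ over $B$ with
\[ u\circ g-u=w-v_\lambda,\qquad w=\textstyle\int w_s\,ds\in\fg . \]
Consider the pro-algebraic group of all formal automorphisms $g$ of $(X,x)$ over $B$ for which $u\circ g-u$ is constant on the fibres. The map $g\mapsto t^m(u\circ g-u)$ is a homomorphism to a vector group, algebraic modulo each power of the maximal ideal. The image of an algebraic homomorphism to a vector group is the image of its differential. The Lie algebra of our group lies in $\hat\fg$. Hence $w-v_\lambda\in\hat\fg$, and so $v_\lambda\in\fg$.

\smallskip\noindent
\emph{Step 3: Hodge structure.} If $D$ dominates $B$, the map $H_1(\Phi)\to\La_D$ is induced by $\Phi\to T$. Otherwise restrict to a disc transversal to $f(D)$ at $b$, and take a section $s$ through $x$. The map $x'\mapsto x'-s(f(x'))$, with values in $G$ modulo its vector subgroup, is meromorphic. By the N\'eron mapping property \cite[Ch.~10]{BLR}, it restricts to a meromorphic map from $\Phi$ to the connected special fibre of the N\'eron model. The first homology of that fibre is $\La_D$ with its limit mixed Hodge structure \cite[10.1]{De}. For the constant factor in case (T), and in case (R), the group does not degenerate and is its own model. In all cases $H_1(\Phi)\to\La_D$ is a morphism of mixed Hodge structures.
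\end{proof}

\section{Deformations coming from the Mumford--Tate group}

\noindent
Let $U$ be Zariski open in a compact K\"ahler manifold, and $\mathbb V$ a polarizable variation of weight $w$ on $U$. We use the mixed Hodge structure on $H^i(U,\mathbb V)$; see \cite{Sa}, and \cite{CKS,Mo} for the K\"ahler case.
\begin{itemize}
\item It has weights $\ge i+w$, and it is graded-polarizable if $U$ is algebraic.
\item It is compatible with pull-backs, cup products, residues and restriction to boundary divisors.
\item Its Hodge filtration is computed by the logarithmic de Rham complex, whose spectral sequence degenerates at $E_1$. The same holds with real coefficients.
\end{itemize}
All classes to which we apply the next construction lie in the parts of lowest weight, which are pure.

Let $\mathbf M$ be the Mumford--Tate group of the sum of the finitely many pure rational Hodge structures occurring in the rest of the paper. These need not be polarizable. Let $\mathbf N\subset\mathbf M$ be the normal subgroup acting trivially on the polarizable objects of the tensor category that they generate. Then $\mathbf M/\mathbf N$ is reductive, and an object is polarizable exactly when $\mathbf N$ acts trivially on it. The Lie algebra $\fn$ of $\mathbf N$ is a Hodge structure of weight $0$. An element $\mu\in\fn_\C$ acts as a derivation and commutes with Hodge morphisms. \emph{It kills every class pulled back from an algebraic variety.}

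To define the action on $H^1(U,\La_c)=H^1(U)\otimes\La_c$, we let $\mu$ act on the first factor only. This amounts to giving $\La_c$ the trivial Hodge structure, so that all coefficient systems are polarizable. Their flat endomorphisms form polarizable Hodge structures. Hence $\mu$ commutes with every flat endomorphism of the coefficients, whether or not it respects the Hodge filtration.

\medskip\noindent
Put $V=H_1(X,\Q)$. Outside case (P), the invariant cycle theorem gives an exact sequence
\[ 0\to\La_c\to V\to H_1(B,\Q)\to0 . \]
Choose a retraction $e_c\in\operatorname{Hom}(V,\La_c)=H^1(X,\La_c)$. By the degeneration of the Leray spectral sequence, there is a class $e_v\in W_0H^1(f^{-1}(B^0),\La_v)$ which induces the projection $H_1(F)\to\La_v$ on the fibres. We take both classes $\Gamma$-invariant, and put $e=e_c+e_v$.

Let $\mu\in\fn^{1,-1}$. Since $\mu$ kills $H_1(B)$, the class $\mu e_c$ is $-\mu:V_\C\to\La_{c,\C}$. It is a holomorphic $1$-form with values in $\cF^0\La_c$.

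Modulo $H^1(B^0,\La_v)$, the class $e_v$ is of Hodge type. As $\mu$ kills $H^1(B^0,\La_v)$, it follows that $\mu e_v\in\cF^1W_0H^1(B^0,\La_v)$. So $\mu e_v$ is a closed logarithmic form on $B$ with values in $\cF^0\La_v^{\rm can}$. Residues of classes in $W_0$ vanish in $(\La_v/N\La_v)(-1)$, which has weights $\ge1$. The residues of our form therefore lie in $\cF^0\cap\operatorname{Im}N=0$, and the form has no poles.

We denote by
\[ \theta_\mu\in H^0(X,\Omega^1_X\otimes\cF^0\La^{\rm can}) \]
the lift of the sum of these two forms.

\medskip\noindent
We need a second supply of forms, in cases (T) and (R). Since $\dim T\le3$, at most one simple constituent $V_0$ of $V$ is not polarizable, and it has multiplicity one. If there is none, put $\fm=0$. Otherwise let $V'\subset\La_c$ be the smallest Hodge substructure of $V$ having $V_0$ as a constituent, and $V''\subset V$ the largest one not having it. Then $V'/(V'\cap V'')=V_0$. Put
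\[ \fm=\{\nu\in\End(V)^\Gamma:\ \nu(V)\subset V',\ \nu(V'')=0\}. \]
An element $\nu\in\fm^{1,-1}$ is a holomorphic $1$-form with values in $\cF^0\La_c$. Let $\theta_\nu$ be its lift to $\cF^0\La^{\rm can}$.

\begin{prop}\label{adapt}
The forms $\theta_\mu$ and $\theta_\nu$ are adapted.
\end{prop}

\begin{proof}
Let $\theta$ be one of them, and $\theta_T$ its image in $\La_T^{\rm can}$. Both are $\Gamma$-invariant by construction.

\smallskip\noindent
\emph{Closedness.} The logarithmic $2$-form $\nabla\theta$ has values in $\C^k$. It represents $\pm\ell\cup[\theta_T]$, where $\ell\in H^1(B^0,\La_T^\vee)^k$ is the class of the extension $\La$. For $\theta_\nu$ there is nothing to prove unless we are in case (R) with $T$ simple. Then $b\mapsto L_b$ is constant and $\ell=0$.

For $\theta_\mu$ we have $\ell\cup\mu e=\mu(\ell\cup e)$. Restrict to the union of the open orbits. Over each contractible open set of $B^0$, the class $e$ lifts uniquely to a class with coefficients in $\La$ which is the identity on the fibres. So the obstruction $\ell\cup e$ to a global lift is represented by a \v Cech cocycle on $B^0$, and $\mu$ kills it. A logarithmic form which is exact on a Zariski open set is zero. Hence $\nabla\theta=0$.

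\smallskip\noindent
\emph{Reduction to $A_D$.} Fix $D$, and let $\mathcal K'\subset A_D$ be the image of $\mathcal K_D$. By Lemma \ref{loc}, $\La_D/\mathcal K_D$ is a mixed Hodge structure whose weight $-2$ part has type $(-1,-1)$. So its $\cF^0$ injects into $(A_D/\mathcal K')_\C$. As $\mathcal K_D\subset\cL_D$, it suffices to show that the image of $\theta_T|_D$ in $A_D/\mathcal K'$ vanishes.

\smallskip\noindent
\emph{The forms $\theta_\mu$.} The class $e$ has no residue along $D$, by the weight argument above. So it restricts to a class $e_D\in H^1(D^0,A_D)$, and $\mu e_D$ is the class of $\theta_T|_D$. Since $e$ is the identity on nearby fibres, $e_D$ maps $H_1(\Phi)$ onto $\mathcal K'$.

The local system $A_D$ is semisimple. Choose a flat endomorphism $q$ with kernel $\mathcal K'$. Then $qe_D$ vanishes on $\Phi$, so it is pulled back from the algebraic variety $R$. Therefore
\[ q(\mu e_D)=\mu(qe_D)=0 . \]
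Thus $\theta_T|_D$ is exact with coefficients in $A_D/\mathcal K'$. With its true Hodge structure, this quotient is a variation of weight $-1$, polarizable over $\mathbb R$, and our form takes values in its $\cF^0$. By degeneration at $E_1$ the form is zero.

\smallskip\noindent
\emph{The forms $\theta_\nu$.} If $H_1(D)$ maps into $V''$, then $\theta_T|_D=0$. Otherwise the image of $H_1(D)$ has the constituent $V_0$. The quotient of $H_1(D)$ by $H_1(\Phi)$ is the first homology of a projective model of $R$, and is polarizable. So the image of $H_1(\Phi)$ in $V$ also has the constituent $V_0$. This image is the projection of $\mathcal K'$ to $\La_c$. Since $A_{D,v}$ is polarizable, $\mathcal K'\cap\La_c$ has the constituent $V_0$, and so contains $V'$. But $\theta_T$ takes values in $V'$.
\end{proof}

\section{Ruled fibres which are not homogeneous}

\noindent
In case (R$'$) the translations of $T$ do not lift to $F$. They do lift locally, and the periodic fields are replaced by a Heisenberg algebra.

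Choose a hermitian metric on $L$ with $T$-invariant curvature form $c$. For $\lambda\in\La_{T}\otimes\mathbb R$ the form $\iota_\lambda c$ is closed. Let $\La$ be the real local system on $Y$ of pairs $(\lambda,h)$, where $h$ is a local function with $dh=\iota_\lambda c$. These pairs are the infinitesimal automorphisms of $L$ with its metric and connection that cover the fields $\lambda$. So they define holomorphic vertical fields on $\PP(\cO\oplus L)$, whose brackets are the central elements $\pm c(\lambda,\lambda')$. The metric is unique up to a function on $B$, so the construction is $\Gamma$-equivariant over $B^0$. Put $X^0=f^{-1}(B^0)$, and define $\cL_D$ as before.

At $y\in Y$, let $\cF^0\La$ consist of the pairs with $\lambda\in\cF^0\La_T$ and $h(y)=0$. It maps isomorphically to $\cF^0\La_T$. We have $\La_v=0$, and $\fm=0$ because $T$ is an extension of elliptic curves. So $\theta_\mu$ is defined as in Section 5.

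\begin{prop}\label{heis}
In case {\rm(R$'$)} the forms $\theta_\mu$ are adapted, and Proposition \ref{glue} holds for them.
\end{prop}

\begin{proof}
Write $\theta_T=\sum\theta^j\lambda_j$ in a basis of $\cF^0\La_T$. Then $\nabla\theta_\mu$ is the holomorphic $2$-form $\sum\theta^j\wedge\iota_{\lambda_j}c$. Up to sign, $\mu$ and $\sum\theta^j\wedge\iota_{\lambda_j}$ agree on $H^1(Y)$ and on $H^*(B)$. Both are derivations, and these classes generate $H^*(Y)$. Since $\mu c_1(L)=0$, we get $\nabla\theta_\mu=0$.

The primitives $s_x$ take values in the flat preimage of $\cF^0\La_T$. This subalgebra and its conjugate are commutative, because $c$ has type $(1,1)$. So the fields $v_{c_{xy}}$ commute, which is all that the proof of Proposition \ref{glue} needs.

It remains to check the condition along a component $D$ of $\Delta$. We use the maps (\ref{Psi}).

\smallskip\noindent
\emph{Suppose $\psi$ is not constant on $f(D)$.} We show that $\cL_D$ is all of $\La$. Blow up $B$ so that $Z=f(D)$ is a divisor. Then $\Psi$ maps $Y_Z/E$ onto a component of $\Pic(T)$, which is not algebraic. So $Y_Z/E$ is not Moishezon, and as in Section 2 no proper subvariety of $Y_Z$ dominates $Z$. In particular $D$ maps onto $Y_Z$. Also, no bundle $L^i\otimes\cO(jY_Z)$ with $i\neq0$ has a non-zero meromorphic section on $Y_Z$: its divisor would not dominate $Z$, whereas $c_1(L_b)\ne0$.

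The centre of $D$ on $\PP(\cO\oplus L)$ is therefore either the whole divisor over $Y_Z$, or its intersection with one of the two fixed sections. Any other multisection over $Y_Z$ would have as its norm a section of the excluded kind. Blow up the centre and repeat. Every new divisor compactifies the $\G_m$-bundle of some $L^i\otimes\cO(jY_Z)$ with $i\ne0$, so the same argument applies. Thus $D$ is reached by blowing up finitely many strata of the divisor formed by $Y_Z$ and the two sections. All our fields are tangent to these strata, so they are holomorphic along $D$.

\smallskip\noindent
\emph{Suppose $\psi(f(D))$ is a point.} Near this point choose a local section of the restriction map $\Pic(T)\to\Pic^0(E)$, in the component containing $\Psi(Y/E)$. Subtracting it from $\Psi$ gives a holomorphic map $\rho$ from a neighbourhood of $D$ to the elliptic curve $\Pic^0(T/E)$.

The components of the general fibres of $(f,\rho)$ are the ruled surfaces $\PP(\cO\oplus L_b|_E)$. An extension of $E$ by $\G_m$ acts on each of them with an open orbit. Its periodic fields span the subsystem $\La'\subset\La$ of pairs with $\lambda$ tangent to $E$. For these pairs $dh$ is pulled back by $\psi$. So $h$ is single-valued near $D$, and they give a meromorphic frame there.

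The proof of Lemma \ref{loc} takes place near $D$, and only requires the base to be open in a projective manifold. It therefore applies to $(f,\rho)$, and gives a mixed Hodge substructure $\mathcal K_D\subset\La'$ contained in $\cL_D$. The image of $\mathcal K_D$ in $\La_T$ is $e(H_1(\Phi))$. As in Proposition \ref{adapt}, $\theta_T|_D$ takes values in this image. Hence $\theta_\mu|_D$ takes values in $\cF^0\La'$, and then in $\mathcal K_D$.
\end{proof}

\section{The projective members}

\noindent
We now compute the effect of the deformations $X_\theta$ on periods. The parameter spaces are vector spaces, so we may ignore overall signs.

\begin{proof}[Proof of Proposition \ref{A}]
By Lemma \ref{desc} and Propositions \ref{list} and \ref{surf}, we may assume that $X$ is of type (T), (R) or (R$'$). Let $\Theta$ be spanned by the $\theta_\mu$ and the $\theta_\nu$. Let $\mathbf K\subset GL(V)$ be generated by the image of $\mathbf N$ and the invertible elements of $1+\fm$. This group is normalised by $\mathbf M$. If $\mathfrak k$ is its Lie algebra, the $\La_c$-components $\theta_c$ of the forms in $\Theta$ fill out $\mathfrak k^{1,-1}$.

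For a holomorphic $1$-form $\varphi$ on $X$, the function $\varphi(v_\lambda)$ is constant, equal to the period of $\varphi$ on $\lambda$. So the regluing changes the local primitives of $\varphi$ by constants. We obtain a holomorphic form on $X_\theta$ with class $[\varphi]+\varphi\circ\bar\theta_c$. Dually,
\[ \cF^0H_1(X_\theta)=(1-\bar\theta_c)\,\cF^0V=\exp(-\bar\theta_c)\,\cF^0V . \]
Since $\mathfrak k_\C=\mathfrak k^{-1,1}\oplus\cF^0\mathfrak k$, these filtrations fill a neighbourhood of $\cF^0V$ in its $\mathbf K(\C)$-orbit. Let $h$ be the Hodge structure of $V$. We show that its orbit under $\mathbf K(\mathbb R)$ contains polarizable structures obtained from elements arbitrarily close to $1$.

Suppose first that $V_0$ exists. Approximate a $\Gamma$-invariant real polarization of $V_0$ by an invariant rational form. Polar decomposition gives a nearby $\Gamma$-invariant complex structure polarized by this form. It is conjugate to the given one by a real $\Gamma$-equivariant automorphism close to $1$. The map $\fm\to\End(V_0)^\Gamma$ is onto, so this automorphism lifts to $1+\fm_{\mathbb R}$. We get a structure $h'$ near $h$ all of whose constituents are polarizable. If $V_0$ does not exist, put $h'=h$.

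Let $\mathbf M'=\mathbf U\rtimes\mathbf L$ be a Levi decomposition over $\Q$ of the Mumford--Tate group of $h'$. Write $\mathbf{KM}$ for the group generated by $\mathbf K$ and the image of $\mathbf M$. Then $\mathbf M'\subset\mathbf{KM}$, and $h$ and $h'$ have the same image in the reductive group $\mathbf{KM}/\mathbf K$. So $\mathbf M'$ maps onto this group, and $\mathbf U\subset\mathbf K$.

We have $h'=uh''u^{-1}$, with $u\in\mathbf U(\mathbb R)$ and $h''$ factoring through $\mathbf L$. The structure $h''$ is the direct sum of the constituents of $h'$, hence polarizable. For $u'\in\mathbf U(\Q)$ close to $u$, the structure $u'h''u'^{-1}$ is polarizable and close to $h'$.

Thus $H_1(X_\theta)$ is polarizable for arbitrarily small $\theta$, and so is its substructure $\La_c$. As $\La_v$ has rank $\le2$, the Albanese torus of the general fibre of $X_\theta\to B$ is projective. This fibre is still bimeromorphic to its Albanese torus, or is a $\PP^1$-bundle over it. Hence $X_\theta\in\cM$.
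\end{proof}

\begin{proof}[Proof of Proposition \ref{B}]
We may assume that $X$ is of type (P). The forms $\theta=\theta_\mu$ are pulled back from $B$, and so are their primitives $s_x$. Thus $X_\theta$ is obtained by regluing preimages of open sets of $B$, with a cocycle whose image in $H^1(B^0,\La_{T,\C})$ is $\bar\mu e$.

Let $Q$ polarize $\La_T$. The class $\frac12Q(e\cup e)$ has lowest weight, so it extends to $\alpha\in H^2(X,\Q)$. On $F$ it is the pull-back of an ample class of $T$. Put
\[ I=\ker\big(H^2(X,\Q)\to H^2(F,\Q)\big),\qquad I'=\ker\big(I\to H^1(B^0,R^1f_*\Q)\big). \]

Let $C\subset B$ be a general complete intersection curve, and $X_C=f^{-1}(C)$. On $C$ the sheaves $R^if_*\cO$ are locally free, by \cite{Ta} and duality. So the $(0,2)$-part on $X_C$ of a class $\beta\in\alpha+I$ lies in $H^1(C,R^1f_*\cO)$. A multiple of $\beta$ is locally over $C$ the class of a line bundle, and the $(0,2)$-part is the cocycle of the differences of these bundles.

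Translating such a bundle by the flow of $v_\lambda$ adds the corresponding multiple of $\iota_\lambda\alpha$ to this difference. The class $\bar\mu\alpha=Q(\bar\mu e\cup e)$ arises from $\bar\mu e$ by the same contraction. Therefore, in $H^1(C,R^1f_*\cO)$,
\begin{equation}\label{eff}
(\beta|_{X_{\theta,C}})^{0,2}=\big((\beta+\bar\mu\alpha)|_{X_C}\big)^{0,2}.
\end{equation}
The classes in $I'$ have type $(1,1)$ on $X_C$, so only the class modulo $I'$ matters.

The Hodge structure $J=(\Q\alpha+I)/I'$ is an extension of $\Q(-1)$ by the polarizable structure $I/I'$. So $\mathbf N$ acts on $J$ through a vector group, and $\mu\mapsto\mu\alpha$ is a Hodge morphism from $\fn(-1)$ onto a substructure $W\subset I/I'$. The action on $J/W$ is trivial. Hence $J/W$ is polarizable, and the extension splits modulo $W$. There is thus a class $\beta_0\in\alpha+I$ whose image in $J$ satisfies
\[ \beta_0^{0,2}\in W^{0,2}=\fn^{-1,1}\alpha . \]
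The rational points of $W$ project densely to $W^{0,2}$. Subtracting one of them from $\beta_0$, we find $\beta\in\alpha+I$ with $\beta^{0,2}=-\bar\mu\alpha$ in $J_\C$ and $\bar\mu$ arbitrarily small.

By (\ref{eff}), $\beta$ is a Hodge class on $X_{\theta,C}$ for every such $C$. A multiple of it is the class of a line bundle which, on $F$, is the pull-back of an ample bundle on $T$. Its direct images define a meromorphic map from $X_{\theta,C}$ to a projective variety. The general fibres of this map are those of $F\to T$, which are rational. So $X_{\theta,C}$ is Moishezon.

Two general points of $B$ lie on such a curve $C$. By Campana's criterion $X_\theta$ is Moishezon. It is K\"ahler for small $\theta$, hence projective. This proves Proposition \ref{B}, and with it Theorem \ref{main}.
\end{proof}

\end{document}
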